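# Weyl group elements and Frobenius splitting of unipotent classes

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be an almost simple, simply connected algebraic group over an algebraically closed field $\mathbf k$ of characteristic $p>0$. Let $\mathfrak g$ be its Lie algebra, $B$ a Borel subgroup and $W$ the Weyl group, with length function $l$. In [L1] Lusztig constructed a map $\Phi$ from the set of conjugacy classes of $W$ onto the set of unipotent classes of $G$. Suppose that $C$ is an elliptic class and that $w\in C$ has minimal length. Then $\Phi(C)$ is the smallest unipotent class which meets $BwB$. This is known for every $p$, the last cases (classical groups with $p=2$) being due to Lusztig and Xue [LX]. Moreover, by [L1], [L2] (see [LX, 0.2]), for every $p$:

(a) *$\Phi(C)$ meets $BwB$ and has codimension $l(w)$ in $G$.*

This is a rigidity property: it implies that $\Phi(C)\cap BwB$ has no moduli under conjugation by $B$. In this paper we show that such rigidity controls the singularities of closures of unipotent classes in characteristic $p$.

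**0.2.** In characteristic $0$, the normalization of the closure of a nilpotent orbit is Gorenstein with rational singularities (Hinich [Hi], Panyushev [P]). Also, dominant line bundles on the cotangent bundle of a partial flag variety have no higher cohomology (see Broer [Br]). Both results rest on the Grauert–Riemenschneider theorem, which fails in characteristic $p$.

Their analogues in characteristic $p$ are known in type $A$ (Donkin [Do], Mehta and van der Kallen [MK]). In good characteristic they are known for the full flag variety and the regular and subregular orbits (Kumar, Lauritzen and Thomsen [KLT]), and for some further Richardson orbits (Thomsen [Th]); see [BK, Ch. 5]. For a fixed root system they hold when $p$ exceeds an unspecified bound, by reduction from characteristic $0$ ([Ha], [MS]). To my knowledge the general case has remained open.

Assume that $p$ is a good prime for $G$. Let $\mathcal O$ be any nilpotent orbit in $\mathfrak g$ or any unipotent class in $G$. We prove:

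(a) *The normalization of the closure of $\mathcal O$ is strongly $F$-regular and Gorenstein. In particular it is Frobenius split, Cohen–Macaulay and pseudo-rational.*

(b) *The $G$-module $\mathbf k[\mathcal O]$ has a good filtration.*

(c) *For any parabolic subgroup $Q$, the variety $T^*(G/Q)$ is Frobenius split. If $\mathcal L$ is the inverse image of a globally generated line bundle on $G/Q$, then $H^i(T^*(G/Q),\mathcal L)=0$ for $i>0$, and $H^0(T^*(G/Q),\mathcal L)$ has a good filtration.*

For orthogonal and symplectic groups this covers every $p\ge3$ in every rank. When the closure of $\mathcal O$ is normal (for classical groups see [XS]), (a) and (b) apply to the closure itself. We do not address the question of which closures are normal.

The following holds without restriction on $p$.

(d) *If $g\in G$ is a distinguished unipotent element and $H$ is the identity component of its reduced centralizer, then $G/H$ is Frobenius split and $\mathbf k[G/H]$ has a good filtration.*

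**0.3.** All of these are deduced from Theorem 1.3. The splitting is given by a matrix coefficient of the Steinberg module, as in [MK] and [KLT]. On any class with an invariant volume form, this coefficient defines a map which sends $1$ to a constant, and the whole difficulty is to show that the constant is not zero.

The usual method ([MR], [LMP]) is to find a point of the variety at which an iterated residue can be computed. Here we find such a point at infinity. We embed an open part of the class in a space of galleries of Borel subgroups closed up by a group element. One boundary stratum of this space is the rigid intersection in 0.1(a), or its non-elliptic analogue found by Sevostyanov [Se].

Such spaces of galleries go back to Lusztig's theory of character sheaves; see [Tr], [KW] for recent work. For a fixed regular semisimple element their Frobenius splitting is studied in [BHL].

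## 1. The main results

**1.1.** In this section $p$ is arbitrary. Let $T\subset B$ be a maximal torus, $U$ the unipotent radical of $B$, $B^-$ the opposite Borel subgroup and $\nu=\dim U$. Lie algebras are denoted by gothic letters. Let $\Delta$ be the set of roots, those of $\mathfrak u$ being positive. The half sum $\rho$ of the positive roots is regarded as a character of $B$. Let $V=X_*(T)\otimes\mathbf R$. For $w\in W$ let $\dot w\in G$ be a representative and let $V^w$ be the fixed space. Let $w_0$ be the longest element of $W$.

Let $f\in\mathbf k[G]$ be the function such that $f(u^-b)=\rho(b)$ for $b\in B$ and $u^-\in B^-$ unipotent. It is nonzero exactly on $B^-B$. For $n\ge1$, $f^n$ is the highest weight matrix coefficient of the simple module with highest weight $n\rho$.

A *volume form* is a nowhere vanishing regular differential form of top degree. We fix a bi-invariant volume form $\omega_G$ on $G$. An additive map $\theta$ is *$p^{-n}$-linear* if $\theta(a^{p^n}a')=a\theta(a')$.

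On a smooth variety $X$, let $\kappa$ be the Cartier operator on rational forms of top degree [BK, 1.3]. It is $p^{-1}$-linear, preserves regular forms, kills exact forms and commutes with inverse image under generically étale maps. In local coordinates $t_1,\dots,t_d$, with multi-index notation, $\kappa(t^a\,dt/t)$ is $t^{a/p}\,dt/t$ if $p$ divides $a$ and is $0$ otherwise. This formula gives:

(a) *$\kappa$ does not kill an invariant volume form on a torus;*

(b) *on forms with at most simple poles along $t_1\cdots t_j=0$, $\kappa$ commutes with the iterated residue along $t_1=\dots=t_j=0$.*

If $\omega$ is a volume form on $X$, we define a $p^{-1}$-linear endomorphism of the structure sheaf by
$$\kappa_\omega(a)=\kappa(a\omega)/\omega.$$
Any $p^{-1}$-linear endomorphism is of the form $a\mapsto\kappa_\omega(ra)$ for a unique $r\in\mathbf k[X]$. The variety $X$ is *Frobenius split* if one of them sends $1$ to $1$.

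**1.2.** Let $P\supset B$ be a parabolic subgroup with unipotent radical $N$ and Levi subgroup $L\supset T$. Let $\Delta_N,\Delta_L$ be the corresponding sets of roots. For $w\in W$ we say that $(w,P)$ is *admissible* if $w$ fixes each root in $\Delta_L$ and there exists $h\in V$, annihilated by $\Delta_L$, such that
$$\alpha(h)>0,\qquad \alpha(2h-wh-w^{-1}h)>0\qquad\text{for all }\alpha\in\Delta_N.$$

Admissible pairs arise from the following construction of [Se] and [HN]. Write the orthogonal complement of $V^w$ as a direct sum of $w$-stable subspaces $V_1,\dots,V_m$ such that $w+w^{-1}=2\cos\theta_i$ on $V_i$, with $0<\theta_i\le\pi$. Choose $h_i\in V_i$ not annihilated by any root which is nonzero on $V_i$. Put $h=\sum\epsilon^ih_i$ with $\epsilon>0$ small. After conjugating these data by $W$ we may assume that $h$ is dominant; let $P$ be the parabolic subgroup which it defines. Then $\Delta_L$ is the set of roots fixed by $w$. For $\alpha\in\Delta_N$ the first nonzero number $\alpha(h_i)$ is positive, and
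$$2h-wh-w^{-1}h=\sum\epsilon^i(2-2\cos\theta_i)h_i.$$
Hence $(w,P)$ is admissible.

A unipotent class $\gamma$ is said to be *strict* if there is an admissible pair $(w,P)$ such that
$$\gamma\cap P\dot wP\ne\emptyset,\qquad \dim G-\dim\gamma=l(w)+|\Delta_L|+\dim V^w.\tag{$*$}$$
We shall use two known results.

(a) *For any $p$ and any elliptic class $C$, the class $\Phi(C)$ is strict.*

Indeed, for $w\in C$ the construction above gives $P=B$. If the $V_i$ are the eigenspaces of $w+w^{-1}$, arranged by increasing $\theta_i$, it gives an element of minimal length in $C$ [HN, §5]. Then $(*)$ is 0.1(a).

(b) *If $p$ is good, every unipotent class is strict.*

This is contained in the main theorem of [Se]; see also [Du]. To a pair $(w,P)$ constructed as above, Sevostyanov attaches a subvariety $\Sigma\subset P\dot wP$ of dimension $l(w)+|\Delta_L|+\dim V^w$. He proves that, in good characteristic, for every conjugacy class $\gamma$ the pair can be chosen so that $\gamma$ meets $\Sigma$ and $\dim\gamma+\dim\Sigma=\dim G$. The proof is based on Lusztig's map and on a case by case comparison of dimensions.

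**Theorem 1.3.** *Let $\gamma$ be a strict unipotent class. Let $X$ be a variety with a transitive $G$-action, a $G$-invariant volume form $\omega$ and a $G$-equivariant morphism $\phi:X\to\gamma$ with finite fibres. Then $\kappa_\omega((f\circ\phi)^{p-1})$ is a nonzero constant. The variety $X$ is Frobenius split and $\mathbf k[X]$ has a good filtration.*

The proof occupies 1.4–1.10. We fix an admissible pair $(w,P)$ satisfying 1.2$(*)$. We write $f$ also for $f\circ\phi$, and $X_f$ for the open subset of $X$ where $f\ne0$.

**1.4.** We show:

(a) *$\kappa_\omega(f^{p-1})$ is a constant $c\in\mathbf k$.*

Let $St$ be the simple $G$-module with highest weight $(p-1)\rho$ and let $E=St^*\otimes St$. Taking matrix coefficients and composing with $\phi$ gives a map of $G$-modules $\iota:E\to\mathbf k[X]$ whose image contains $f^{p-1}$.

Let $\xi\in\mathfrak g$ and $a\in\mathbf k[X]$. Since $\omega$ is invariant, $(\xi a)\omega$ is the Lie derivative of the top degree form $a\omega$, so it is exact. Thus $\kappa_\omega\circ\iota$ vanishes on $\mathfrak gE$.

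The weight $(p-1)\rho$ is restricted, so $St$ is a simple $\mathfrak g$-module by Curtis' theorem. Hence $E/\mathfrak gE$, which is dual to $\operatorname{End}_{\mathfrak g}(St)$, has dimension $1$. It follows that $\kappa_\omega(\iota(E))$ is a $G$-stable subspace of $\mathbf k[X]$ of dimension at most $1$. Since $G$ has no nontrivial characters and is transitive on $X$, this subspace consists of constants. This proves (a).

Dividing by $f$, we get
$$\kappa(\omega/f)=c\,\omega/f\quad\text{on }X_f.\tag{b}$$
It remains to show that $c\ne0$.

**1.5.** The next statement is an infinitesimal form of the cross-section theorems of [HL] and [Se]. Let $\mathfrak p^\perp\subset\mathfrak g^*$ be the annihilator of $\mathfrak p$.

(a) *An element $g\in P\dot wP$ fixes no nonzero vector in $\mathfrak n\subset\mathfrak g$ or in $\mathfrak p^\perp\subset\mathfrak g^*$.*

Both subspaces are $P$-stable and have their weights in $\Delta_N$. Since $\dot w$ normalizes $L$, we may conjugate by $N$ and assume that $g=\dot wxn$ with $x\in L$, $n\in N$. Suppose that $v\ne0$ is a fixed vector in one of the two subspaces. Put $v'=nv$, so that $v=\dot wxv'$.

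Let $h$ be as in 1.2, and give the weight $\alpha$ the degree $\alpha(h)$. Since $n-1$ raises degrees, $v$ and $v'$ have the same component of lowest degree. Let $\alpha\in\Delta_N$ be a weight of this component.

The sum of the weight spaces in a coset of $\mathbf Z\Delta_L$ is $L$-stable and lies in a single degree. Both $v$ and $v'$ have a nonzero component in the coset of $\alpha$. Hence $v=\dot wxv'$ has a nonzero component in the coset of $w\alpha$, and $v'=x^{-1}\dot w^{-1}v$ has one in the coset of $w^{-1}\alpha$. By minimality,
$$(w\alpha)(h)\ge\alpha(h),\qquad(w^{-1}\alpha)(h)\ge\alpha(h).$$
Adding, we get $\alpha(2h-wh-w^{-1}h)\le0$, which contradicts admissibility. This proves (a).

**1.6.** For a simple reflection $s$ let $P_s=B\cup BsB$. For a sequence $\mathbf s=(s_1,\dots,s_m)$ of simple reflections let
$$\mathcal P(\mathbf s)=P_{s_1}\times^B\dots\times^BP_{s_m},$$
with $\mathcal P(\mathbf s)=B$ if $m=0$. This is a smooth variety of dimension $m+\dim B$, on which $B$ acts on the left and on the right. Let $\mu:\mathcal P(\mathbf s)\to G$ be the product map. Let $D_i$ be the divisor where the $i$-th entry lies in $B$. The $D_i$ are smooth and cross normally.

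We need the following form of the computation of the canonical bundle of a Bott–Samelson variety [MR].

(a) *There is a rational form $\Omega$ of top degree on $\mathcal P(\mathbf s)$ with divisor $-\sum D_i$, which is multiplied by $\rho(b)$ under left translation by $b\in B$ and by $\rho(b)^{-1}$ under right translation by $b$.*

For $m=0$ we take $\rho^{-1}$ times a right invariant volume form on $B$. Let $m\ge1$ and let $\Omega'$ be the form on $\mathcal P'=\mathcal P(s_2,\dots,s_m)$. Let $\alpha$ be the simple root of $s=s_1$. Using the corresponding homomorphism $SL_2\to G$, we choose $\dot s$ and parametrizations $u_{\pm\alpha}$ of the root subgroups so that, for $\lambda\ne0$,
$$u_{-\alpha}(\lambda)=u_\alpha(\lambda^{-1})\dot s\,b_\lambda,\qquad b_\lambda\in B,\quad\rho(b_\lambda)=\lambda.$$
The variety $\mathcal P(\mathbf s)=P_s\times^B\mathcal P'$ is covered by two copies of $\mathbf A^1\times\mathcal P'$, embedded by
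$$(\lambda,z)\mapsto[u_\alpha(\lambda)\dot s,z],\qquad(\lambda',z')\mapsto[u_{-\alpha}(\lambda'),z'].$$
The first is the complement of $D_1$. In the second, $D_1$ is given by $\lambda'=0$. On the overlap we have $\lambda=1/\lambda'$ and $z=b_{\lambda'}z'$. Hence
$$\Omega:=d\lambda\wedge\Omega'(z)=-\frac{d\lambda'}{\lambda'}\wedge\Omega'(z')$$
has the required divisor.

The behaviour under right translation is inherited from $\Omega'$. Left translation by $b$ replaces $\lambda$ by $\alpha(b)\lambda+\text{const}$. It translates $z$ by an element of $B$ on which $\rho$ takes the value $(s\rho)(b)$. Since $\alpha+s\rho=\rho$, this proves (a).

**1.7.** Let $w_L$ be the longest element of the Weyl group of $L$. Since $w$ fixes $\Delta_L$ pointwise, $l(w_Lw)=l(w_L)+l(w)$. Choose a reduced expression of $w_0$ which begins with a reduced expression of $w_L$, and another which begins with a reduced expression of $w_Lw$. Let $\mathbf s$ be their concatenation and let $\mathcal P=\mathcal P(\mathbf s)$. For $J\subset[1,2\nu]$ let $\mathcal P_J$ be the stratum consisting of the points which lie on $D_j$ exactly for $j\in J$.

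Define
$$\psi:\mathcal P\times X\to G,\qquad\psi(z,x)=\mu(z)\phi(x)^{-1}.$$
The group $B$ acts on $\mathcal P\times X$ by $b(z,x)=(bzb^{-1},bx)$, and $\psi$ is equivariant for the conjugation action on $G$.

Let $Z_J$ be the set of points of $\psi^{-1}(1)\cap(\mathcal P_J\times X)$ at which the restriction of $\psi$ to $\mathcal P_J\times X$ is smooth. Let $Z=\bigcup_JZ_J$. At a point of $Z_J$, the map $\psi$ together with local equations of the $D_j$ ($j\in J$) defines a smooth map to $G\times\mathbf A^J$. Hence $Z$ is open in $\psi^{-1}(1)$ and is smooth of pure dimension $\nu+\dim X$. The $D_j$ cut out on $Z$ a divisor with normal crossings, whose strata are the $Z_J$. In particular $Z_\emptyset$ is dense in $Z$.

Dividing $\Omega\wedge\omega$ by $\psi^*\omega_G$, we obtain a rational form $\Omega_Z$ of top degree on $Z$. It has no zeros and has simple poles along the $D_j$. By 1.6(a):

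(a) *$b\in B$ multiplies $\Omega_Z$ by $\rho(b)^2$.*

Let $\eta$ be the contraction of $\Omega_Z$ with the $\nu$ vector fields given by a basis of $\mathfrak u$. It is a form of degree $\dim X$. We show:

(b) *After multiplying $\Omega$ by a scalar, we have $\eta|_{Z_\emptyset}=\pi^*(\omega/f)$ for a morphism $\pi:Z_\emptyset\to X_f$.*

We have $\mathcal P_\emptyset=Bw_0B\times^BBw_0B$, and there is an isomorphism
$$U\times B^-B\to\mathcal P_\emptyset,\qquad(u,y)\mapsto[u\dot w_0,\dot w_0^{-1}yu^{-1}].$$
Under it $\mu$ becomes $uyu^{-1}$. Let $du$ be an invariant volume form on $U$. Right translation by $b$ sends $(u,y)$ to $(u,yu^{-1}bu)$, so it multiplies $du\wedge\omega_G/f(y)$ by $\rho(b)^{-1}$. The ratio of this form and $\Omega$ is therefore an invertible function on $\mathcal P_\emptyset/B\cong\mathbf A^{2\nu}$. It is constant, and we may assume that it is $1$.

Now identify $U\times B^-B\times X$ with $\mathcal P_\emptyset\times X$, using the isomorphism above and sending $x$ to $ux$. Then $U$ acts by translation on the first factor, and
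$$\psi=u\,y\phi(x)^{-1}u^{-1},\qquad\Omega\wedge\omega=du\wedge\frac{\omega_G}{f(y)}\wedge\omega.$$
For fixed $u$ and $x$, the map $\psi$ is an open immersion in $y$ which preserves $\omega_G$. Hence $Z_\emptyset$ is the whole locus $y=\phi(x)$, which is $U\times X_f$, and on it $\Omega_Z=\pm du\wedge\omega/f$. This proves (b), with $\pi$ the second projection.

**1.8.** From now on $J$ is the complement in $[1,2\nu]$ of the two initial segments chosen in 1.7. Thus
$$\mathcal P_J=Bw_LB\times^BBw_LwB,\qquad|J|=2\nu-l(w)-|\Delta_L|.$$
Since $Bw_LB$ is open and dense in $P$, its square is $P$. Hence $\mu(\mathcal P_J)=P\dot wB=P\dot wP$. By 1.2$(*)$ there is a point
$$o=([g_1,g_2],x)\in\mathcal P_J\times X\quad\text{with}\quad g:=g_1g_2=\phi(x).$$
We show:

(a) *$o\in Z_J$;*

(b) *the map $\mathfrak u\to T_oZ_J$ given by the action is injective;*

(c) *the orbit $Bo$ is open in $Z_J$.*

Since $g_1\in Bw_LB$, we have
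$$\mathfrak b+\operatorname{Ad}(g_1)\mathfrak b=\mathfrak p,\qquad\mathfrak u\cap\operatorname{Ad}(g_1)\mathfrak b=\mathfrak n.$$
We can move $o$ inside $\mathcal P_J\times X$ by replacing $g_1$ by $bg_1$ or by $g_1b$ ($b\in B$), and by moving $x$ by $G$. Hence the image of the differential of $\psi|_{\mathcal P_J\times X}$ at $o$ contains
$$\mathfrak b+\operatorname{Ad}(g_1)\mathfrak b+(\operatorname{Ad}(g)-1)\mathfrak g.$$
A linear form which vanishes on this space is a $g$-fixed vector in $\mathfrak p^\perp$. It is zero by 1.5(a). This proves (a).

Suppose that the vector field of $\xi\in\mathfrak u$ vanishes at $o$. Apply the $B$-equivariant maps $\mu:\mathcal P_J\to G$ and $\mathcal P_J\to G/B$, $[g_1,g_2]\mapsto g_1B$. We see that $\operatorname{Ad}(g)\xi=\xi$ and $\xi\in\operatorname{Ad}(g_1)\mathfrak b$. Thus $\xi$ is a $g$-fixed vector in $\mathfrak n$, and it is zero by 1.5(a). This proves (b).

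By the equality in 1.2$(*)$,
$$\dim Z_J=\nu+\dim\gamma-|J|=\dim B-\dim V^w.$$
Suppose that $b\in B$ fixes $o$, and let $\bar b$ be its image in $T$. Then $b_1=g_1^{-1}bg_1$ lies in $B$, and $g_2^{-1}b_1g_2=b$. Therefore $\bar b_1=w_L(\bar b)$ and $\bar b=(w_Lw)^{-1}(\bar b_1)=w^{-1}(\bar b)$. So the image in $T$ of the stabilizer of $o$ has dimension at most $\dim V^w$. By (b), the stabilizer meets $U$ in a finite group. Hence $\dim Bo\ge\dim Z_J$, which proves (c).

**1.9.** We prove that $c\ne0$.

Let $\Omega_J$ be the iterated residue of $\Omega_Z$ along $Z_J$. It is a volume form on $Z_J$. Let $\eta_J$ be its contraction with our basis of $\mathfrak u$. Since $B$ preserves each $D_j$, 1.7(a) holds also for $\Omega_J$. Since $\rho(b)^2$ is the determinant of $\operatorname{Ad}(b)$ on $\mathfrak u$, the form $\eta_J$ is $B$-invariant.

Let $B_o$ be the scheme-theoretic stabilizer of $o$. The quotient $A=B/UB_o$ is a torus. The natural map $q:Bo\to A$ is smooth, and its fibres are the $U$-orbits. By 1.8(b) and homogeneity, our $\nu$ vector fields form a basis of the relative tangent bundle of $q$. In view of 1.8(c), the restriction of $\eta_J$ to $Bo$ is therefore a nowhere vanishing section of the inverse image of the canonical bundle of $A$. Being $B$-invariant, it satisfies
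$$\eta_J|_{Bo}=q^*\omega_A\tag{a}$$
for some invariant volume form $\omega_A$ on $A$.

Choose a smooth irreducible locally closed subvariety $S\subset Z$ through $o$ such that $T_oS$ is a complement to the image of $\mathfrak u$ in $T_oZ$. Then $\dim S=\dim X$. The image of $\mathfrak u$ is tangent to $Z_J$, so $S$ meets $Z_J$ transversally at $o$. After shrinking $S$, local equations $t_j$ of the $D_j$ ($j\in J$) form part of a coordinate system on $S$, the intersection $S_J=S\cap Z_J$ is contained in $Bo$, and $q|_{S_J}$ is étale.

Near $o$ write
$$\Omega_Z=\Big(\bigwedge_{j\in J}\frac{dt_j}{t_j}\Big)\wedge\Omega''$$
with $\Omega''$ regular, so that $\Omega''$ restricts to $\Omega_J$. The vector fields from $\mathfrak u$ are tangent to the $D_j$, so their contractions with the $dt_j/t_j$ are regular. It follows that the top degree form $\eta|_S$ has at most simple poles along the divisors $t_j=0$, and that its iterated residue along $S_J$ is $\pm\eta_J|_{S_J}$.

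By (a) and 1.1(a), this residue is not killed by $\kappa$. By 1.1(b),
$$\kappa(\eta|_S)\ne0.$$
On the dense open subset $S\cap Z_\emptyset$ of $S$, the form $\eta|_S$ is the inverse image of $\omega/f$ under $\pi$, by 1.7(b). Since it is nonzero, $\pi:S\cap Z_\emptyset\to X_f$ is generically étale. Then 1.4(b) gives $\kappa(\eta|_S)=c\,\eta|_S$. Hence $c\ne0$.

**1.10.** The map $a\mapsto c^{-1}\kappa_\omega(f^{p-1}a)$ is a Frobenius splitting of $X$. Regarded as a section of the $(1-p)$-th power of the canonical bundle, it is a multiple of $f^{p-1}\omega^{1-p}$.

Identify $E$ with $St\otimes St$ by self-duality. This section is then the image of the product of a lowest weight vector and a highest weight vector under the map of $G$-modules $v\mapsto\iota(v)\omega^{1-p}$. Hence the splitting is $B$-canonical [BK, 4.1.6].

By Mathieu's theorem [BK, 4.2.13], on a $G$-variety with a $B$-canonical splitting, the space of sections of any $G$-linearized line bundle has a good filtration. Theorem 1.3 is proved.

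We deduce 0.2(d). By construction, $\Phi$ takes a non-elliptic class to a class which meets a proper Levi subgroup. So the class of a distinguished element $g$ is $\Phi(C)$ with $C$ elliptic, and it is strict by 1.2(a). The group $H$ is unipotent, so $G/H$ has an invariant volume form. Theorem 1.3 therefore applies to $X=G/H$.

## 2. Nilpotent orbits

**2.1.** In this section $p$ is good. Let $\hat G=GL_n$ if $G=SL_n$, and let $\hat G=G$ otherwise. The groups $G$ and $\hat G$ have the same nilpotent orbits. We use the following standard facts ([J], [BR]).

The nilpotent cone is $G$-equivariantly isomorphic to the unipotent variety, and it has finitely many orbits. The scheme-theoretic centralizer $\hat G_e$ of a nilpotent element $e$ is smooth, and the Lie algebra of $\hat G$ has a nondegenerate invariant form. So each nilpotent orbit carries the Kirillov–Kostant symplectic form and has even dimension. For each nilpotent $e$ there is a cocharacter $\tau$ with $\operatorname{Ad}(\tau(t))e=t^2e$.

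By a *cover* of a nilpotent orbit $\mathcal O$ we mean a variety $X$ with a transitive $\hat G$-action and an equivariant map $X\to\mathcal O$ with finite fibres. The scheme-theoretic stabilizer $H$ of a point over $e$ lies between $\hat G_e^\circ$ and $\hat G_e$. Hence $X=\hat G/H$ is finite and étale over $\mathcal O$. The Pfaffian of the symplectic form gives an invariant volume form $\omega$ on $X$.

The connected group $\tau(\mathbf G_m)$ normalizes $\hat G_e$, and so it normalizes $H$. Thus $\sigma_t(yH)=y\tau(t)H$ defines an action of $\mathbf G_m$ on $X$ which commutes with $\hat G$ and lifts multiplication by $t^2$ on $\mathcal O$. Any such lift satisfies
$$\sigma_t^*\omega=t^d\omega,\qquad\sigma_t^*\kappa_\omega(a)=t^{d/p-d}\,\kappa_\omega(\sigma_t^*a),\qquad d=\dim X.\tag{a}$$

Let $\tilde X$ be the normalization of the closure of $\mathcal O$ in the function field of $X$. It contains $X$ as an open subset whose complement has codimension at least $2$. Hence $\tilde X=\operatorname{Spec}R$ with $R=\mathbf k[X]$. The group $\hat G\times\mathbf G_m$ acts on $\tilde X$, and $\hat G$ has finitely many orbits there.

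Recall that $R$ is *strongly $F$-regular* if for each nonzero $a\in R$ there are $n\ge1$ and a $p^{-n}$-linear map $R\to R$ sending $a$ to $1$.

**Theorem 2.2.** *For any cover $X$ of a nilpotent orbit, the ring $R=\mathbf k[X]$ is strongly $F$-regular and Gorenstein, and it has a good filtration as a $G$-module.*

The case $X=\mathcal O$ gives 0.2(a),(b). By 1.2(b), Theorem 1.3 applies to $X$. This gives the good filtration. It also gives an element $r_0\in R$ with $\kappa_\omega(r_0)=1$, so that $\kappa_\omega:R\to R$ is surjective.

The rest of the proof is given in 2.3 and 2.4. The idea of passing from a splitting to $F$-regularity by means of a grading goes back to [FW]. The ideals used in 2.3 are those of [Sc].

**2.3.** We say that an ideal $I\subset R$ is *stable* if $\kappa_\omega(I)\subset I$. We show:

(a) *The only stable ideals are $0$ and $R$.*

Suppose that $I\ne0,R$ is stable. If $a^p\in I$ then $a=\kappa_\omega(a^pr_0)\in I$, so $I$ is radical.

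The zero set of $I$ does not meet $X$. Indeed, let $t_1,\dots,t_d$ be coordinates centred at a point of $X$. The ideal generated by $I$ in the local ring is preserved by $\kappa_\omega$, hence by $\kappa_{dt}$. Let $a\in I$ be nonzero and let $t^m$ be a monomial which occurs in its expansion. If $p^n$ exceeds all the $m_i$, then
$$\kappa_{dt}^n\Big(a\prod_it_i^{p^n-1-m_i}\Big)$$
has nonzero constant term, so it is a unit.

Thus $I$ contains the ideal of $\tilde X-X$, and so does each translate of $I$ under $\hat G\times\mathbf G_m$. These translates are stable, because the group multiplies $\omega$ by scalars. Replacing $I$ by their intersection, we may assume that $I$ is invariant.

Let $\mathfrak q$ be a minimal prime over $I$. It is invariant, since the group is connected. It is also stable. To see this, choose $s\notin\mathfrak q$ lying in all the other minimal primes over $I$. For $a\in\mathfrak q$ we have $s^pa\in I$, so $s\kappa_\omega(a)=\kappa_\omega(s^pa)\in\mathfrak q$, and hence $\kappa_\omega(a)\in\mathfrak q$.

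Therefore $\kappa_\omega$ induces a surjective, hence nonzero, $p^{-1}$-linear endomorphism $\kappa'$ of $R/\mathfrak q$. The variety $\operatorname{Spec}(R/\mathfrak q)$ has an open $\hat G$-orbit $X'$. This orbit is $\mathbf G_m$-stable and is a cover of a nilpotent orbit of dimension $d'<d$. Let $\omega'$ be its volume form as in 2.1.

On $X'$ we have $\kappa'(a)=\kappa_{\omega'}(ra)$ for a unique nonzero $r\in\mathbf k[X']$. Both $\kappa'$ and $\kappa_{\omega'}$ commute with $\hat G$, so $r$ is invariant and hence constant. Comparing 2.1(a) for $X$ and for $X'$, we get
$$t^{d/p-d}=t^{d'/p-d'}\quad\text{for all }t\in\mathbf k^*.$$
This forces $d=d'$, a contradiction. This proves (a).

**2.4.** Let $a\in R$ be nonzero. The ideals $I_n=\kappa_\omega^n(aR)$ increase with $n$, because
$$I_{n+1}\supset\kappa_\omega^{n+1}(a^pR)=\kappa_\omega^n(a\,\kappa_\omega(R))=I_n.$$
Their union is nonzero and stable. By 2.3(a):

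(a) *There are $n\ge1$ and $r\in R$ such that $\kappa_\omega^n(ra)=1$.*

Thus $R$ is strongly $F$-regular. It is therefore Cohen–Macaulay [HH] and pseudo-rational [Sm]. Its canonical module is reflexive and is generated by $\omega$ on $X$, whose complement has codimension at least $2$. So this module is free and $R$ is Gorenstein. Theorem 2.2 is proved.

**2.5.** We prove 0.2(c). Let $Y=T^*(G/Q)$. Using the invariant form, we regard the moment map as a projective morphism from $Y$ to the nilpotent cone. By Richardson's theorem, $Y$ has an open $\hat G$-orbit $X$ which is a cover of a nilpotent orbit $\mathcal O$. The ring $\mathbf k[Y]$ is the integral closure of $\mathbf k[\overline{\mathcal O}]$ in the function field of $X$, so it equals $R=\mathbf k[X]$. The map $Y\to\operatorname{Spec}R$ is projective and birational.

The cotangent bundle $Y$ has an invariant volume form, whose restriction to $X$ is a multiple of $\omega$. Hence $\kappa_\omega$ is defined on the structure sheaf $\mathcal O_Y$. The functions in $\iota(E)\subset R$ are regular on $Y$. So the splitting of 1.10 extends to a $B$-canonical splitting of $Y$. By Mathieu's theorem, $H^0(Y,\mathcal L)$ has a good filtration. Since $Y$ is split and is projective over an affine variety, ample line bundles on $Y$ have no higher cohomology [BK, 1.2.8].

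Let $\mathcal A$ be an ample line bundle on $Y$ with a nonzero section $s$. Since $Y$ is projective and birational over an affine variety, $\mathcal A^{-1}$ also has a nonzero section $s'$. Apply 2.4(a) to $a=ss'\in R$, and let $F$ be the absolute Frobenius map of $Y$. The map
$$\mathcal O_Y\to F^n_*\mathcal A,\qquad1\mapsto s,$$
has the left inverse $v\mapsto\kappa_\omega^n(rs'v)$.

Tensoring with $\mathcal L$, we see that $H^i(Y,\mathcal L)$ embeds in $H^i(Y,\mathcal L^{p^n}\otimes\mathcal A)$. The bundle $\mathcal L^{p^n}\otimes\mathcal A$ is ample, because $\mathcal L$ is globally generated. Hence $H^i(Y,\mathcal L)=0$ for $i>0$. This proves 0.2(c).

Let $\mathcal T$ be the tangent bundle of $G/Q$ and let $\mathcal L_0$ be a globally generated line bundle on $G/Q$. By 0.2(c), the bundles $S^j\mathcal T\otimes\mathcal L_0$ have no higher cohomology. So the characters of the modules $H^0(G/Q,S^j\mathcal T\otimes\mathcal L_0)$ are Euler characteristics, and they are the same in every good characteristic as in characteristic $0$.
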